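\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=magenta,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cls}[1]{\mathsf{#1}}
\renewcommand{\P}{\cls{P}}
\newcommand{\E}{\cls{E}}
\newcommand{\FP}{\cls{FP}}
\newcommand{\NP}{\cls{NP}}
\newcommand{\MA}{\cls{MA}}
\newcommand{\coRP}{\cls{coRP}}
\newcommand{\prMA}{\mathrm{pr}\cls{MA}}
\newcommand{\SAT}{\mathrm{SAT}}
\newcommand{\Avoid}{\textnormal{\textsc{Avoid}}}
\newcommand{\Range}{\mathrm{Range}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\opt}{\mathrm{opt}}
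\newcommand{\agr}{\mathrm{agr}}
\newcommand{\Chk}{\mathsf{Check}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}

\title{Near-Maximum Circuit Lower Bounds from Merlin-Arthur Queries,\\ Almost Everywhere and Without Advice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the Range Avoidance problem in deterministic polynomial time with a promise-$\MA$ oracle, on every input and with no advice. As a result, one exponential-time machine, given any oracle consistent with $\prMA$, computes a function of circuit complexity above $2^n/n$ for \emph{all} large $n$. Ren and Williams obtained this bound for infinitely many $n$, with one bit of advice. Among $\NP$-hard oracles ours is the weakest possible. In particular, $\prMA\subseteq\P^{\NP}$ if and only if $\E^{\NP}$ requires near-maximum circuits almost everywhere.

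The hard function may depend on how queries outside the promise are answered. For branching programs we remove the promise altogether: $\E^{\MA}$, with no advice, requires size $2^{\Omega(n)}$ for all large $n$.
\end{abstract}

\tableofcontents

\section{Introduction}

Almost all Boolean functions on $n$ bits need circuits of size about $2^n/n$~\cite{Sha49}. How much computational power does it take to name one? For a long time the best answer was $\E^{\Sigma_2\P}$~\cite{Kan82,MVW99}. For smaller classes, down to exponential-time Merlin-Arthur, only half-exponential bounds were known~\cite{BFT98,MVW99}.

Chen, Hirahara, and Ren~\cite{CHR24} placed a near-maximum hard function in $\cls{S_2E}/_1$. Their iterative win-win argument needs a bit of advice, and guarantees hardness only on a sparse set of input lengths. Li~\cite{Li24} removed both restrictions, and Korten and Pitassi~\cite{KP24} lowered the class to $\cls{L_2E}$, which is defined by the linear ordering principle. Chen, Li, and Liang~\cite{CLL25} proved an infinitely-often bound for exponential-time Arthur-Merlin with subexponential advice.

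Most recently, Ren and Williams~\cite{RW26} proved that $\E^{\prMA}/_1\not\subseteq\cls{SIZE}[2^n/n]$. Their oracle sits at the bottom of the chain $\P^{\prMA}\subseteq\cls{L_2P}\subseteq\P^{\mathrm{pr}\cls{SBP}}$ of Hirsch and Volkovich~\cite{HV26a}. Their proof is again an iterative win-win argument, and it has the same two restrictions: it uses advice, and the hard input lengths may be exponentially far apart. We ask whether Merlin-Arthur queries suffice on every length, with no advice.

\subsection{Our Results}

An oracle is \emph{consistent with $\prMA$} if it correctly answers all instances of the standard $\prMA$-complete problem that satisfy the promise. A computation is \emph{smart} if it asks only such instances.

\begin{theorem}[Main Result]\label{thm:main}
There is a deterministic $2^{O(n)}$-time oracle machine $M$, taking no advice, and a constant $n_0$ such that:
\begin{enumerate}
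\item For every oracle $O$ consistent with $\prMA$ and every $n\ge n_0$, the function computed by $M^O$ on $n$-bit inputs has no circuit of size $2^n/n$.
\item For infinitely many $n$, the machine $M$ is smart on all inputs of length $n$.
\end{enumerate}
\end{theorem}

The first item is the new one, and its proof does not use~\cite{RW26}. The second is inherited from~\cite{RW26}. With it, Theorem~\ref{thm:main} contains their lower bound, as one sees by letting an advice bit mark the smart lengths.

\paragraph{Range Avoidance on every input.}
In the problem $\Avoid$~\cite{KKMP21,Kor21}, the input is a circuit $C:\bits^n\to\bits^{n+1}$ and the goal is a string outside $\Range(C)$. The algorithm of~\cite{RW26} takes one bit of advice and succeeds on infinitely many lengths. To our knowledge, the weakest oracle previously known to suffice on all inputs was one for $\cls{L_2P}$~\cite{KP24}.

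\begin{theorem}\label{thm:avoid}
$\Avoid\in\FP^{\prMA}$. That is, one deterministic polynomial-time algorithm solves every instance of $\Avoid$, given any oracle consistent with $\prMA$.
\end{theorem}

The proof is short, uses no PCPs, and relativizes. It also identifies exactly which $\NP$-hard oracles yield almost-everywhere near-maximum lower bounds.

\begin{corollary}\label{cor:equiv}
For every language $O$ with $\SAT\in\P^O$, the following are equivalent:
\begin{enumerate}
\item Some language in $\P^O$ is consistent with $\prMA$.
\item $\Avoid\in\FP^O$.
\item Some language in $\E^O$ has circuit complexity above $2^n/n$ for all large $n$.
\end{enumerate}
\end{corollary}

For $O=\SAT$, derandomizing $\prMA$ into $\P^{\NP}$ is thus \emph{equivalent} to an almost-everywhere near-maximum lower bound for $\E^{\NP}$. Ayd{\i}nl{\i}o\u{g}lu, Gutfreund, Hitchcock, and Kawachi~\cite{AGHK11} derived such a bound from the derandomization of $\mathrm{pr}\cls{AM}$. From that of $\prMA$, the theorem of~\cite{RW26} gives an infinitely-often bound.

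\begin{remark}\label{rem:valued}
Membership of a \emph{language} in $\E^{\prMA}$ requires the same output for all consistent oracles. Like the algorithm of~\cite{AGHK11}, ours may return different solutions for different oracles. Hence Theorem~\ref{thm:main} shows that $\E^O$ is hard almost everywhere for each consistent $O$. It does not exhibit a single advice-free language that serves for all $O$.
\end{remark}

\paragraph{Removing the promise.}
The best answer to Remark~\ref{rem:valued} would be a lower bound for $\E^{\MA}$, where the oracle is an ordinary language. We do not achieve this for general circuits. We do achieve it for branching programs, and therefore for formula size and circuit depth.

\begin{theorem}\label{thm:bp}
There are a constant $\delta>0$ and a language in $\E^{\MA}$ that requires branching programs of size $2^{\delta n}$ for all large $n$. The oracle can be taken in $\exists\cdot\coRP\subseteq\MA$.
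\end{theorem}

We know of no earlier exponential lower bound for this class, even against formulas. If $\P=\cls{RP}$, the oracle lies in $\NP$, and so the same bound holds for $\E^{\NP}$. This is a purely Boolean lower bound from the derandomization of \emph{languages}. By comparison, the theorem of Kabanets and Impagliazzo~\cite{KI04} gives a Boolean or an arithmetic one. See~\cite{CGGM26} for recent work on lower bounds from identity testing.

\subsection{Techniques}

\subsubsection{Following the Agreement Down a Tree}

Given $G:\bits^n\to\bits^{2n}$, a seed $x$ generates a binary tree in which the children of a label are the two halves of its image~\cite{GGM86}. The Je\v{r}\'abek--Korten reduction~\cite{Jer04,Kor21} tries to express a long table as the leaves of such a tree, by inverting $G$ from the bottom up. A failed inversion solves $\Avoid$. Li~\cite{Li24} applied this to the table of all $2n$-bit strings, where failure is certain. Ren and Williams use PCPs to certify that a run of the reduction is exactly right.

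We give up exactness and go from the top down. For each subtable, consider the largest \emph{fraction} of its entries that a single tree gets right. A $\prMA$ oracle can approximate this number and find a nearly optimal seed. Take nearly optimal seeds for the two halves of a subtable. If their concatenation has no preimage, we are done. Otherwise, the agreement of the subtable is at least about the average of the agreements of its halves, and we move to the worse half. The agreement starts at $2^{-n}$ or less, so it is still below $1$ when we reach a single entry. That entry is outside the range.

\subsubsection{Tables That Certify Larger Tables}

Approximate agreement inherently needs a promise. For Theorem~\ref{thm:bp} we need exact statements about exponentially long tables, with certificates whose validity is a \emph{language} in $\coRP$.

Suppose that $G$ has low degree and large stretch, and that each block of a table is an output of $G$. Interpolate the seeds by polynomials $W$. The number of local constraints violated in each block is then given by one more polynomial $P$, which can be checked against $W$ at a random point. This step is the Merlin-Arthur protocol of Aaronson and Wigderson~\cite{AW09} and Williams~\cite{Wil16}. Since the stretch is much larger than the degree, the values of $W$ and $P$ fit in a \emph{smaller} table, together with a computation verifying their degrees. We certify that table in the same way, and continue until the table has polynomial size.

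Some tables have no certificate. With the oracle we find a certified table and a small change to it that destroys certifiability. Trying to carry out this change produces either a non-output of $G$ or the same situation one level down. Updating a compressed memory is an idea of Korten~\cite{Kor22}, and the recursion is in the spirit of incrementally verifiable computation~\cite{Val08}.

\section{Preliminaries}

Circuits have fan-in two, and their size is the number of gates. Branching programs are deterministic and acyclic, and their size is the number of nodes. We write $x\circ y$ for concatenation. Exponential-time machines may ask exponentially long queries.

\subsection{Merlin-Arthur Oracles}

The standard $\prMA$-complete problem takes a circuit $A(w,r)$ as input. It is a Yes instance if $\Pr_r[A(w,r)=1]=1$ for some $w$, and a No instance if $\Pr_r[A(w,r)=1]\le1/2$ for all $w$. Every promise problem with a Merlin-Arthur protocol reduces to it, even if the protocol has two-sided error~\cite{ZF87}. A consistent oracle is a language that contains all Yes instances and no No instances. Our definition of $\FP^{\prMA}$ is the usual one~\cite{BF99,HV26b}. A $\SAT$ query is the case in which $A$ ignores $r$, so it always satisfies the promise.

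A language is in $\exists\cdot\coRP$ if it has the form $\{x:\exists w\in\bits^{\poly(|x|)},\ (x,w)\in V\}$ for some language $V\in\coRP$. This class contains $\NP$ and is contained in $\MA$.

\subsection{Approximate Maximization}

For a circuit $A(x,z)$, let $\opt(A):=\max_x\Pr_z[A(x,z)=1]$. The next lemma is a standard prefix search; compare~\cite{Gol11}.

\begin{lemma}\label{lem:max}
Given $A$, $1^k$, and any oracle consistent with $\prMA$, one can compute in polynomial time a number $e$ and a string $x$ with
\[|e-\opt(A)|\le 1/k\qquad\text{and}\qquad\Pr_z[A(x,z)=1]\ge\opt(A)-1/k.\]
\end{lemma}
\begin{proof}
Let $K:=2(|x|+1)k$. Distinguishing $\opt(A)\ge(t+1)/K$ from $\opt(A)\le t/K$ is in $\prMA$: Merlin sends $x$, and Arthur takes $O(K^2)$ samples. Let $t\in\{0,\dots,K\}$ be least such that the oracle answers No. It exists because $t=K$ is a No instance. The answer at $t$ shows that $\opt(A)<(t+1)/K$. If $t>0$, the answer at $t-1$ shows that $\opt(A)>(t-1)/K$. So $e:=t/K$ is within $1/K$ of $\opt(A)$.

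Now fix the bits of $x$ one at a time. Each time, estimate the optimum under both values of the bit, and keep the value with the larger estimate. Each bit lowers the optimum by at most $2/K$.
\end{proof}

\subsection{Range Avoidance and Hard Truth Tables}

\begin{lemma}[\cite{Kor21}]\label{lem:stretch}
$\Avoid$ reduces, in polynomial time with a $\SAT$ oracle, to finding a non-output of a circuit $G:\bits^n\to\bits^{2n}$.
\end{lemma}
\begin{proof}
Let $C_1:=C$. If $C_i(x)=w\circ r$ with $|w|=n$, let $C_{i+1}(x):=C(w)\circ r$. Put $G:=C_n$. Suppose $y\circ r\notin\Range(C_{i+1})$, where $|y|=n+1$. Either $y\notin\Range(C)$, or the oracle finds $w$ with $C(w)=y$, and then $w\circ r\notin\Range(C_i)$. Repeat.
\end{proof}

A circuit with $n$ inputs and at most $s$ gates has an efficiently decodable description of length $(s+1)(\log_2(n+s)+O(1))$~\cite{FM05}. For $s=\lfloor 2^n/n\rfloor$ and large $n$, this is less than $2^n$. So in time $2^{O(n)}$ we can build an $\Avoid$ instance
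\[\mathsf{TT}_n:\bits^{2^n-1}\to\bits^{2^n}\]
whose range contains every truth table of circuit complexity at most $2^n/n$.

\section{An Almost-Everywhere Circuit Lower Bound}

\subsection{The Algorithm for Range Avoidance}

Fix $G:\bits^n\to\bits^{2n}$, and write $G(x)=G_0(x)\circ G_1(x)$ with halves of length $n$. For $z=z_1\cdots z_k$, let $G_z(x):=G_{z_k}(\cdots G_{z_1}(x)\cdots)$. For the empty string $\varepsilon$, let $G_\varepsilon(x):=x$. For a string $u$ of length at most $2n$, define
\[\agr(u,x):=\Pr_{z\in\bits^{2n-|u|}}\bigl[G(G_z(x))=u\circ z\bigr],\qquad v(u):=\max_{x\in\bits^n}\agr(u,x).\]

\begin{lemma}\label{lem:agr}
The following hold.
\begin{enumerate}
\item $v(\varepsilon)\le2^{-n}$.
\item If $|u|=2n$ and $u\in\Range(G)$, then $v(u)=1$.
\item If $|u|<2n$ and $G(x)=x_0\circ x_1$, then $\agr(u,x)=\frac12\bigl(\agr(u\circ0,x_0)+\agr(u\circ1,x_1)\bigr)$.
\end{enumerate}
\end{lemma}
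\begin{proof}
If $G(G_z(x))=z$, then $z\in\Range(G)$, and the range has density at most $2^{-n}$. This proves the first item. For the second, take $x$ to be a preimage of $u$. For the third, write $z=b\circ z'$ and note that $G_z(x)=G_{z'}(x_b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:avoid}]
By Lemma~\ref{lem:stretch}, it suffices to find a non-output of $G$. Let $\eta:=1/(16n)$. Start with $u:=\varepsilon$, and repeat the following steps while $|u|<2n$.
\begin{enumerate}
\item For each $b\in\bits$, use Lemma~\ref{lem:max} to find $e_b$ and $x_b$ with
\[|e_b-v(u\circ b)|\le\eta\qquad\text{and}\qquad\agr(u\circ b,x_b)\ge v(u\circ b)-\eta.\]
\item Ask the $\SAT$ query ``is $x_0\circ x_1\in\Range(G)$?'' If not, output $x_0\circ x_1$ and halt.
\item Otherwise, choose $b$ with the smaller $e_b$ and replace $u$ by $u\circ b$.
\end{enumerate}
When $|u|=2n$, output $u$.

The event defining $\agr(u,x)$ is decided by a circuit with at most $2n+1$ copies of $G$, so the running time is polynomial. An output in Step~2 is clearly correct. If an iteration reaches Step~3, then $x_0\circ x_1$ has a preimage, and Lemma~\ref{lem:agr}(3) gives
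\[v(u)\ge\min\{v(u\circ0),v(u\circ1)\}-\eta.\]
For the chosen $b$, the value $v(u\circ b)$ exceeds this minimum by at most $2\eta$. Hence $v(u\circ b)\le v(u)+3\eta$. After $2n$ iterations, Lemma~\ref{lem:agr}(1) gives
\[v(u)\le2^{-n}+6n\eta\le\tfrac12+\tfrac38<1.\]
By Lemma~\ref{lem:agr}(2), $u\notin\Range(G)$.
\end{proof}

\subsection{The Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
On an input $a\in\bits^n$, run the algorithm of Theorem~\ref{thm:avoid} on $\mathsf{TT}_n$, and output the bit indexed by $a$ in the resulting table. For a fixed oracle $O$, this table depends only on $n$. It lies outside $\Range(\mathsf{TT}_n)$, which proves the first item.

For the second item we add a preliminary phase. By~\cite{RW26}, there are a $2^{O(n)}$-time oracle machine $M_0$ and bits $\alpha_n$ with the following property. For infinitely many $n$, the machine $M_0$ with advice $\alpha_n$ is smart on length $n$ and computes a function with no circuit of size $2^n/n$. Some bit $\alpha$ equals $\alpha_n$ for infinitely many of these $n$, and we hardwire it.

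The machine $M$ first runs $M_0$, with advice $\alpha$ and a clock, on all inputs of length $n$. It then asks one $\SAT$ query to learn whether the resulting table has a circuit of size $2^n/n$. If not, $M$ uses that table. Otherwise it proceeds as in the first paragraph. The table used is hard in both cases, and on the infinitely many lengths just selected, every query satisfies the promise.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
Theorem~\ref{thm:avoid} gives $(1)\Rightarrow(2)$, and the instances $\mathsf{TT}_n$ give $(2)\Rightarrow(3)$.

The implication $(3)\Rightarrow(1)$ is standard. By~\cite{IW97}, there is a constant $c$ with the following property. From a truth table on $\ell=\lceil c\log s\rceil$ variables with circuit complexity at least $2^{\ell/2}$, one can compute in time $\poly(s)$ a list of strings that fools all circuits of size $s$ with error $1/10$. Given $A(w,r)$ of size $s$, use (3) to compute such a table in time $\poly(s)$ with the oracle $O$. Then ask whether some $w$ satisfies $A(w,r)=1$ for all $r$ in the list. This $\SAT$ query has the right answer on all Yes and No instances.
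\end{proof}

\section{A Lower Bound Without Promises}\label{sec:total}

Theorem~\ref{thm:bp} follows from an algorithm for a special case of Range Avoidance.

\begin{theorem}\label{thm:total}
There are a constant $c\ge2$, a language $O\in\exists\cdot\coRP$, and a deterministic polynomial-time algorithm with oracle $O$ that does the following. It is given $G:\bits^n\to\bits^N$ with $n\ge2$ and $N\ge n^c$, where each output bit is a branching program of size at most $n$. It outputs a string outside $\Range(G)$.
\end{theorem}

We assume that $n$ is large, since bounded $n$ can be handled by enumeration. The oracle will include $\SAT$. If $0^N\notin\Range(G)$, we are done. Otherwise we find a preimage and negate variables so that $G(0^n)=0^N$.

\subsection{Tables and Cost Functions}

Let $J:=2n$, let $q_1<\dots<q_J$ be the first $J$ primes, and let $\Lambda:=2^{n^2}$. Then $q_J\le n^2$ and $q_1\cdots q_J<\Lambda$. Let $p$ be the least prime congruent to $1$ modulo $q_1\cdots q_J\Lambda^3$. By Linnik's theorem~\cite{Lin44}, the least prime congruent to $1$ modulo $d$ is at most $d^{O(1)}$, so $p$ has $O(n^2)$ bits. With the $\SAT$ oracle we find $p$ and, for each $i$, an element $\omega_i\in\F_p^*$ of order $q_i$. We identify $\F_p$ with $\{0,\dots,p-1\}$.

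For $0\le j\le J$, let $H_j$ be the group generated by $\omega_1,\dots,\omega_j$. Each $y\in H_j$ is uniquely a product $\prod_{i\le j}\omega_i^{y_i}$ with \emph{coordinates} $y_i\in\Z_{q_i}$. The coordinate $y_i$ determines and is determined by $y^{|H_j|/q_i}$, so it can be computed in polynomial time.

The parameter $R=\poly(n)$ below will be fixed in Section~\ref{sec:networks}.

\begin{definition}
A \emph{table} at level $j$ is a tuple $A$ of $R$ functions $A_1,\dots,A_R:H_j\to\bits$, called \emph{tracks}. An \emph{atom} is an expression in a variable $y\in H_j$, of one of two forms:
\[A_r(\gamma y)\quad(r\in[R],\ \gamma\in H_j)\qquad\text{or}\qquad[y_i=a]\quad(i\le j,\ a\in\Z_{q_i}).\]
A \emph{test} $t(A,y)$ is a Boolean function of at most three atoms. A \emph{cost function} $\phi$ is a list of at most $R$ pairs $(w,t)$, where $t$ is a test and $w\in\{1,\dots,\Lambda\}$ is its weight. We put
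\[\phi(A):=\sum_{y\in H_j}\ \sum_{(w,t)\in\phi}w\cdot t(A,y).\]
\end{definition}

Note that $0\le\phi(A)\le R\Lambda|H_J|<p$.

\subsection{Compressing a Table}

Call level $j$ \emph{small} if $|H_j|<n^5$, and \emph{large} otherwise. For a large level $j$, let $j'$ be the largest index with $|H_j|/|H_{j'}|\ge n^5$. Put $Z_j:=H_{j'}$ and $m_j:=|Z_j|$, and let $U_j$ be the group generated by $\omega_{j'+1},\dots,\omega_j$. Since each $q_i$ is at most $n^2$,
\begin{equation}\label{eq:sizes}
H_j=Z_j\times U_j,\qquad |U_j|<n^7,\qquad Z_j\subseteq H_{j-1},\qquad |H_{j-1}|\ge n^3m_j.
\end{equation}
The \emph{block} of a level-$j$ table at $z\in Z_j$ is the string $(A_r(zu))_{r\in[R],u\in U_j}$. We choose $c$ so that $n^c\ge Rn^7$, and we name the first $R|U_j|$ output bits of $G$ as $G_{r,u}$.

\begin{definition}
A \emph{$j$-state} is a tuple $(W,P)=(W_1,\dots,W_n,P)$ of univariate polynomials over $\F_p$ such that:
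\begin{itemize}
\item $\deg W_i<m_j$ for each $i$, and $\deg P<3nm_j$;
\item $W(z)\in\bits^n$ and $P(z)<\Lambda$ for all $z\in Z_j$.
\end{itemize}
It defines the level-$j$ table $A^W$ by $A^W_r(zu):=G_{r,u}(W(z))$.
\end{definition}

We store a $j$-state by writing its values on $H_{j-1}$ in binary, on a list $S$ of $(n+1)\lceil\log_2p\rceil$ tracks of a table at level $j-1$. We then say that $S$ \emph{holds} the state. By~\eqref{eq:sizes}, distinct polynomials of degree below $3nm_j$ agree on at most a $3/n^2$ fraction of $H_{j-1}$.

\begin{lemma}\label{lem:arith}
Let $t$ be a test at a large level $j$, let $u\in U_j$, and let $W$ be as in a $j$-state. There is a polynomial $P^W_{t,u}$ of degree below $3nm_j$ such that
\[P^W_{t,u}(z)=t(A^W,zu)\qquad\text{for all }z\in Z_j.\]
Given $G,t,u$, one can efficiently construct $\gamma_1,\gamma_2,\gamma_3\in Z_j$ and a circuit of size $\poly(n)$ that computes $P^W_{t,u}(z)$ from $z,W(\gamma_1z),W(\gamma_2z),W(\gamma_3z)$, for every $z\in\F_p$. The size bound does not depend on $R$ or $N$.
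\end{lemma}
\begin{proof}
Arithmetize each branching program from the sinks up. A node that reads $x_i$, and whose successors have polynomials $f_0$ and $f_1$, receives $(1-x_i)f_0+x_if_1$. This gives a polynomial $\widehat G_{r,u}$ of degree at most $n$ that agrees with $G_{r,u}$ on $\bits^n$. It can be evaluated with $O(n)$ field operations.

Consider an atom at $y=zu$, with $z\in Z_j$. If $\gamma=\gamma'\gamma''$ with $\gamma'\in Z_j$ and $\gamma''\in U_j$, then
\[A^W_r(\gamma zu)=\widehat G_{r,\gamma''u}(W(\gamma'z)),\]
which has degree below $nm_j$ in $z$. The atom $[y_i=a]$ does not depend on $z$ if $i>j'$. If $i\le j'$, it is a function of $z^{m_j/q_i}$, which takes $q_i$ values on $Z_j$. So it is a polynomial of degree below $q_i$ in $z^{m_j/q_i}$. Substitute these polynomials into the multilinear polynomial of $t$.
\end{proof}

For a cost function $\phi$, let $P^W_\phi:=\sum_{(w,t)\in\phi}\sum_{u\in U_j}w\cdot P^W_{t,u}$. All costs are below $p$, so the following holds over the integers:
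\begin{equation}\label{eq:sum}
\sum_{z\in Z_j}P^W_\phi(z)=\phi(A^W).
\end{equation}

\subsection{Computing Inside a Table}\label{sec:networks}

A \emph{network} consists of input tracks and a sequence of \emph{gates}. A gate has a track $r$ of its own and an equation $A_r(y)=f(a,a')$, required for all $y$. Here $f$ is a Boolean function, and $a,a'$ are atoms that mention no tracks other than the inputs and those of earlier gates. The equations determine the gate tracks from the input tracks. The \emph{violation} of a gate is the test $[A_r(y)\ne f(a,a')]$.

Any Boolean circuit that reads the coordinates of $y$ and the entries of tracks at fixed shifts $\gamma y$ is a network, and networks can be composed. In particular, a network can compute the field element $y$ and do arithmetic in $\F_p$.

\begin{lemma}\label{lem:check}
For each large level $j$, there is an efficiently constructible network $\Chk_j$ at level $j-1$, of size $\poly(n)$ independent of $R$ and $N$, with two designated tracks. Its \emph{alarm} track is identically zero if and only if its input tracks hold a $j$-state. Its \emph{mask} track is the indicator of $Z_j$.
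\end{lemma}
\begin{proof}
Membership in $Z_j$ is read from the coordinates. The conditions that the entries encode elements of $\F_p$, and the conditions on the values on $Z_j$, are checked pointwise.

For the degree bounds we use the prime-factor Fourier transform~\cite{Goo58}. Let $f(y)=\sum_{e<|H_{j-1}|}c_ey^e$ be a function on $H_{j-1}$. Then
\[|H_{j-1}|\cdot c_e=\sum_{y\in H_{j-1}}f(y)\prod_{i<j}\omega_i^{-y_ie}.\]
Put $f_0:=f$, and for $1\le i<j$ let
\[f_i(y):=\sum_{a\in\Z_{q_i}}f_{i-1}(\omega_i^ay)\,\omega_i^{-(y_i+a)y_i}.\]
Step $i$ transforms the $i$-th coordinate, and is a network of size $\poly(n)$. At the end, $f_{j-1}(y)=|H_{j-1}|\cdot c_{e(y)}$, where $e(y)<|H_{j-1}|$ satisfies $e(y)\equiv y_i\pmod{q_i}$ for all $i<j$. To check that $\deg f<D$, raise the alarm at $y$ when $e(y)\ge D$ and $f_{j-1}(y)\ne0$.
\end{proof}

For $z_0\in Z_j$, let $\chi_{z_0}(z):=m_j^{-1}\sum_{e<m_j}(z/z_0)^e$. This polynomial is $1$ at $z_0$ and $0$ elsewhere on $Z_j$. As a geometric sum, it can be evaluated in time $\poly(n)$. We use two kinds of \emph{updates} of a state:
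\begin{equation}\label{eq:updates}
(W,P)\mapsto(W+\chi_{z_0}\Delta,\ 0)\quad\text{with }\Delta\in\F_p^n,
\qquad\qquad
(W,P)\mapsto(W,\ P+w\cdot P^W_{t,u}).
\end{equation}
Each update is computed by a network at level $j-1$ that writes the result on new tracks. By Lemma~\ref{lem:arith}, its size is $\poly(n)$, independent of $R$ and $N$.

Let $s=\poly(n)$ bound the sizes of the update networks, the sizes of the networks $\Chk_j$, and the number of tracks that hold a state. We fix $R:=4s$. All cost functions used below have at most $3s+2\le R$ tests.

\begin{definition}
Let $S$ be a list of tracks at level $j-1$, of the right length to hold a $j$-state.
\begin{itemize}
\item The \emph{zero guard} for $S$ gives weight $\Lambda$ to the test $A_r(y)$, for each $r\in S$.
\item A \emph{full guard} for $S$ takes a copy of $\Chk_j$ with inputs $S$, and gives weight $\Lambda$ to its alarm and to the violation of each of its gates.
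\item A \emph{summing cost} for $S$ is a full guard together with the tests ``the mask at $y$ and bit $b$ of $P(y)$ are both $1$'', with weight $2^b$, for $0\le b<\log_2\Lambda$.
\end{itemize}
A \emph{guard} is a zero guard or a full guard.
\end{definition}

Guards are always presented with the list of tracks they use, so they can be recognized in polynomial time. We record the two facts for which they were designed.

\begin{lemma}\label{lem:guard}
If $\phi$ contains a guard for $S$ and $\phi(A)<\Lambda$, then $S$ holds a $j$-state $(W,P)$ in $A$. If moreover $\phi$ is a summing cost for $S$, then $\phi(A)=\sum_{z\in Z_j}P(z)$.
\end{lemma}
\begin{proof}
Every test of weight $\Lambda$ vanishes everywhere. For the zero guard, $S$ therefore holds the state $(0,0)$. For a full guard, all gates are satisfied and the alarm is zero, so Lemma~\ref{lem:check} applies. The remaining tests of a summing cost add up the binary expansions of the numbers $P(z)<\Lambda$ over $z\in Z_j$.
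\end{proof}

\subsection{Certificates and the Oracle}

\begin{definition}
A \emph{certificate} $\kappa$ at level $j$ specifies a cost function $\phi_\kappa$ and an integer \emph{value} $0\le c_\kappa<\Lambda$, and it describes a table $A_\kappa$. It has one of three types.
\begin{itemize}
\item \textbf{Zero.} The table is zero, the value is $0$, and $\phi_\kappa$ is empty or a zero guard. Such a certificate is always valid.
\item \textbf{Explicit} (only for small $j$). The table is written out. The certificate is valid if $\phi_\kappa(A_\kappa)=c_\kappa$.
\item \textbf{Recursive} (only for large $j$). It contains a certificate $\kappa'$ at level $j-1$ with the same value, whose cost function is a summing cost for some $S$. Let $(W,P)$ be the contents of $S$ in $A_{\kappa'}$, and put $A_\kappa:=A^W$. (If some $W_i(z)$ is not a bit, use its lowest bit.) The certificate is valid if $\kappa'$ is valid and $P=P^W_{\phi_\kappa}$.
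\end{itemize}
\end{definition}

A certificate is a chain of at most $J+1$ cost functions and at most one small table, so its length is $\poly(n)$. The column $(A_1(y),\dots,A_R(y))$ of a recursive certificate is computed from a \emph{single} column of $A_{\kappa'}$. Hence every entry of $A_\kappa$ can be computed in polynomial time.

\begin{lemma}\label{lem:valid}
If $\kappa$ is valid, then $\phi_\kappa(A_\kappa)=c_\kappa$. Validity is decidable in $\coRP$.
\end{lemma}
\begin{proof}
The first claim is clear for zero and explicit certificates. For a recursive one, induction gives $\phi_{\kappa'}(A_{\kappa'})=c_\kappa<\Lambda$. By Lemma~\ref{lem:guard}, $(W,P)$ is a $j$-state and $\sum_{z\in Z_j}P(z)=c_\kappa$. Now apply~\eqref{eq:sum}.

To test validity, check the syntax and the last certificate of the chain directly. For each recursive certificate in the chain, say at level $j$ with cost function $\phi$, choose a nearly uniform $z\in H_{j-1}$ and compare $P(z)$ with $P^W_\phi(z)$. By Lemma~\ref{lem:arith}, this reads polynomially many entries of the table at level $j-1$.

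A valid certificate always passes. Suppose that $\kappa$ is invalid and passes the direct checks, and consider the lowest invalid certificate in its chain. The one below it is valid, so $(W,P)$ is a state. Then $P$ and $P^W_\phi$ are distinct polynomials of degree below $3nm_j$, and the comparison fails with probability at least $1/2$.
\end{proof}

\paragraph{The oracle.}
A \emph{request} is a triple $(\kappa,S,\psi)$, where $\kappa$ is a certificate and $\psi$ is a cost function at the same level. We require that either $S$ is empty, or each of $\phi_\kappa$ and $\psi$ contains a guard for $S$. An \emph{answer} to the request is a certificate $\kappa^*$ at that level, with cost function $\psi$, such that $\kappa$ and $\kappa^*$ are both valid and their tables agree on the tracks $S$.

Being an answer is decidable in $\coRP$. We test both certificates for validity, and compare the tracks $S$ at a random point. If both are valid and $S$ is nonempty, then $S$ holds a state in both tables, by Lemmas~\ref{lem:valid} and~\ref{lem:guard}. Distinct states differ at most points, so the comparison is sound.

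The language $O$ is the disjoint union of $\SAT$ and the following problem: given a request, a number, and a string, is there an answer whose value is at most that number and whose encoding begins with that string? Each query also carries $G$, $p$, and the $\omega_i$. We use only that $p$ is a prime of $O(n^2)$ bits in the stated residue class, and that $\omega_i$ has order $q_i$. These conditions can be checked in polynomial time~\cite{AKS04}, and malformed queries are rejected. Thus $O\in\exists\cdot\coRP$.

By binary search and prefix search with $O$, we can find an answer of minimum value, or learn that there is no answer.

\subsection{Descending Through Obstructions}

\begin{definition}
An \emph{obstruction} at level $j$ is a triple $(\kappa,A',\psi)$ such that:
\begin{itemize}
\item $\kappa$ is a valid certificate at level $j$;
\item $A'$ differs from $A_\kappa$ in at most one bit, and is given by the position of that bit;
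\item $\psi(A')<\Lambda$, but no valid certificate has table $A'$ and cost function $\psi$.
\end{itemize}
\end{definition}

Small levels have no obstructions, because explicit certificates are available there.

Let $(\kappa,S,\psi)$ be a request in which $\kappa$ is valid and $\psi(A_\kappa)<\Lambda$. To \emph{switch to $\psi$ keeping $S$} means to replace $\kappa$ by an answer of minimum value. If there is no answer, then $(\kappa,A_\kappa,\psi)$ is an obstruction. In that case the procedure making the switch stops and returns this obstruction.

\begin{lemma}\label{lem:build}
Let $\kappa$ be a valid certificate whose cost function $g$ is a guard for $S$, or let $g$ and $S$ both be empty. Let $\mathcal N$ be a network with inputs $S$ and at most $2s$ gates, whose gate tracks lie outside $S$ and are not mentioned in $g$. In polynomial time with the oracle $O$, we can find one of the following, at the same level:
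\begin{itemize}
\item an obstruction, or
\item a valid certificate of value $0$ that agrees with $\kappa$ on $S$, and whose cost function consists of $g$ and the violations of all gates of $\mathcal N$, with weight $\Lambda$.
\end{itemize}
\end{lemma}
\begin{proof}
We add the gates in order. Suppose the current cost function $h$ consists of $g$ and the violations of the gates added so far. All its weights equal $\Lambda$, so the current value is $0$.

Let $\psi$ be $h$ together with the violation of the next gate, with weight $1$. The current table has $\psi$-cost at most $|H_J|<\Lambda$. Switch to $\psi$ keeping $S$, and call the result $\kappa^*$. Its value is below $\Lambda$, so it equals the number of points at which the new gate is violated.

If the value is positive, find such a point $y$ with $\SAT$ queries. Let $A'$ be $A_{\kappa^*}$ with the new gate's bit at $y$ flipped. This removes the violation at $y$, and affects neither $S$ nor any other term of $\psi$. So $\psi(A')=c_{\kappa^*}-1$. A valid certificate for $A'$ and $\psi$ would be an answer of smaller value than $\kappa^*$. Hence $(\kappa^*,A',\psi)$ is an obstruction.

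If the value is $0$, switch again keeping $S$, this time raising the weight of the new violation to $\Lambda$. Then go on to the next gate.
\end{proof}

\begin{lemma}\label{lem:descent}
Given an obstruction at level $j$, we can find in polynomial time with the oracle $O$ either a string outside $\Range(G)$ or an obstruction at level $j-1$.
\end{lemma}
\begin{proof}
Let $(\kappa,A',\psi)$ be the obstruction, so that $j$ is large. We try to construct a valid certificate for $A'$ and $\psi$. Each step either succeeds or returns one of the two desired objects. Since no such certificate exists, some step must return one.

Throughout, we maintain a valid certificate at level $j-1$ whose cost function is a guard for a list $S$. Initially $S$ holds a state $(W,P)$ with $A^W=A_\kappa$. If $\kappa$ is recursive, we take $\kappa'$ and switch to its guard alone, keeping $S$. If $\kappa$ is a zero certificate, we take a zero certificate with a zero guard. This is correct because $G(0^n)=0^N$.

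\emph{The new seed.} Choose $z_0\in Z_j$ such that $A'$ and $A_\kappa$ agree outside the block at $z_0$. With $\SAT$ queries, look for $x$ such that $G(x)$ begins with the block of $A'$ at $z_0$. If there is none, pad that block to length $N$ and return it. Otherwise put $W':=W+\chi_{z_0}\cdot(x-W(z_0))$, so that $A^{W'}=A'$.

\emph{The sequence of states.} One update of the first kind in~\eqref{eq:updates} takes $(W,P)$ to $(W',0)$. At most $R|U_j|$ updates of the second kind then lead to $(W',P^{W'}_\psi)$. Every tuple on the way is a $j$-state. Indeed, the degree bounds hold by Lemma~\ref{lem:arith}, and on $Z_j$ each partial sum lies between $0$ and $\psi(A')<\Lambda$.

\emph{Performing one update.} The list $S$ and its guard occupy at most $2s$ tracks. On the remaining tracks, lay out the update network, with outputs $S'$, followed by a copy of $\Chk_j$ with inputs $S'$. Apply Lemma~\ref{lem:build} to this network.

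In every table that agrees with ours on $S$ and satisfies these gates, $S'$ holds the next state, and so the new alarm is zero. We may therefore switch, keeping $S$, to the cost function that also gives weight $\Lambda$ to the new alarm. After this switch $S'$ still holds the next state, and the cost function contains a full guard for $S'$. Switch to that guard alone, keeping $S'$, and rename $S'$ as $S$.

\emph{Finishing.} After the last update, $S$ holds $(W',P^{W'}_\psi)$ under a full guard. By~\eqref{eq:sum}, the corresponding summing cost equals $\psi(A')<\Lambda$ on the current table. Switch to it, keeping $S$. If this switch also succeeded, its result would complete a valid recursive certificate at level $j$ with table $A'$ and cost function $\psi$. That is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:total}]
Take the zero certificate at level $J$ with the empty cost function. Apply Lemma~\ref{lem:build} to the network with no inputs and the $n+1$ gates
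\[A_i(y)=[y_i=0]\qquad(1\le i\le n+1).\]
Suppose this returns a certificate. Its table is nonzero and level $J$ is large, so the table has the form $A^W$. We have $H_{n+1}\subseteq Z_J$, because $|H_J|/|H_{n+1}|\ge2^{n-1}\ge n^5$. As $z$ ranges over $Z_J$, the string
\[(A_i(z))_{i\le n+1}=(G_{i,1}(W(z)))_{i\le n+1}\]
therefore takes all $2^{n+1}$ values. But $W(z)$ takes at most $2^n$ values, a contradiction.

So we obtain an obstruction at level $J$. Apply Lemma~\ref{lem:descent} repeatedly. Each application lowers the level by one, all certificates have length bounded by one fixed polynomial, and small levels have no obstructions. After at most $J$ applications we have a string outside $\Range(G)$.
\end{proof}

\subsection{The Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:bp}]
Let $\ell$ be the input length, let $\delta:=1/(4c)$, and let $T:=\lfloor2^{\delta\ell}\rfloor$. Describe a branching program with $T$ nodes in topological order by listing, for each node, its variable and its two successors, or its value if it is a sink. Let $G$ map a description to the truth table of the program. A computation rejects if it meets a malformed entry or an edge that does not go forward.

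For a fixed $a\in\bits^\ell$, the output bit indexed by $a$ is a branching program in the bits of the description. For each node, it has a decision tree of size $O(\ell T^2)$ that reads the node's entry and passes to the tree of the successor selected by $a$. After padding the description with unused bits, $G$ is an instance of Theorem~\ref{thm:total} with $n=O(\ell T^3)$ and $N=2^\ell$. For large $\ell$ we have $N\ge n^c$.

The algorithm of Theorem~\ref{thm:total} is deterministic and its oracle is a fixed language. So for each large $\ell$ it outputs one well-defined truth table, in time $2^{O(\ell)}$. These tables define a language in $\E^O$, and none of them has a branching program of size $T$.
\end{proof}

\section{Discussion}

The statement one would most like is a near-maximum lower bound for exponential-time Merlin-Arthur itself, and it remains open. An almost-everywhere bound for that class would need non-algebrizing techniques, by the barrier of Chen, Hu, and Ren~\cite{CHuR26}. A closer target is the common strengthening of our two lower bounds.

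\begin{question}
Does $\E^{\MA}$, or at least $\E^{\prMA}$, contain a language of circuit complexity above $2^n/n$ for all large $n$?
\end{question}

The proof of Theorem~\ref{thm:total} uses the restriction to branching programs only in Lemma~\ref{lem:arith}. The arithmetization of a general circuit can have exponential degree, and then a state no longer fits in a smaller table. Williams and Xi~\cite{WX26} recently gave Merlin-Arthur protocols with polynomial savings for circuits of unbounded depth. Our recursion needs more than this: a proof that is shorter than the table it certifies, and that can be checked by reading only polynomially many of its exponentially many entries.

\end{document}
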